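\documentclass[10pt, a4paper, leqno]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cO{\mathcal O}
\newcommand\fD{\mathfrak D}
\newcommand\ch{\operatorname{ch}}
\newcommand\CT{\operatorname{CT}}
\newcommand\vol{\operatorname{vol}}
\newcommand\floor{\mathrm{floor}}

\title{Positivity and log-concavity of refined curve counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
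Let $L$ be a very ample line bundle on an arbitrary smooth projective surface. We prove that the G\"ottsche--Shende refinement of the number of $\delta$-nodal curves in $|L|$ has positive and log-concave coefficients, provided that $\delta$ is at most an absolute constant times $h^0(K+L)$. This gives the positivity conjecture of Block and G\"ottsche up to an absolute factor in the ampleness hypothesis. The proof locates the complex zeros of the refined count, using a convergence theorem for tautological integrals on Hilbert schemes of points.

We also prove that the refined counts of floor diagrams for $\PP^2$ are log-concave for a positive proportion of all genera.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

The number of $\delta$-nodal curves in a linear system on a surface has two well-known refinements, both polynomials in a variable $q$. For toric surfaces, Block and G\"ottsche \cite{BG} count tropical curves, or the floor diagrams of \cite{BM}, with $q$-multiplicities. Bousseau \cite{B1,B2} identified these counts with series of Gromov--Witten invariants with a lambda class. For an arbitrary surface $S$ with a line bundle $L$, G\"ottsche and Shende \cite{GS1} define a polynomial $N^\delta_{S,L}(q)$ from the $\chi_{-q}$-genera of relative Hilbert schemes of points.

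The tropical refinement splits the number of curves into nonnegative parts. The polynomial $N^\delta_{S,L}(q)$ is an alternating sum of Hodge numbers, and nothing in its definition suggests that it does the same. Nevertheless, Block and G\"ottsche made the following conjecture \cite[\S 4]{BG}.

\medskip
\noindent\textbf{Positivity conjecture.} \emph{If $L$ is $\delta$-very ample on a smooth projective surface $S$, then the coefficients of $N^\delta_{S,L}(q)$ are nonnegative.}
\medskip

For K3 and abelian surfaces this can be read off from the formulas of \cite{GS2}. It also holds in the toric cases where the two refinements have been matched, such as $\PP^2$ with $\delta\le 10$ \cite{BG}. For a fixed $\delta$ and a high multiple of an ample line bundle, it is a statement about leading terms. The difficulty is to treat all surfaces and all $\delta$ at once, without a positive formula. Our main result is the following (Theorem \ref{thm_main} is a more precise version).

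\begin{thm}\label{thm_intro}
There is an absolute constant $C$ with the following property. Let $L$ be a very ample line bundle on a smooth projective surface $S$, and assume that $1\le\delta\le h^0(K_S+L)/C$. Then $N^\delta_{S,L}(q)=\sum_{k=0}^{2\delta}n_kq^k$, with
\begin{equation}
n_k>0\quad(0\le k\le 2\delta)\,,\qquad n_k^2\ge n_{k-1}n_{k+1}\quad(0<k<2\delta)\,.
\end{equation}
\end{thm}

The range of $\delta$ is optimal up to the value of $C$, because $n_0=\binom{h^0(K_S+L)}{\delta}$ \cite{GS1}.

\begin{cor}\label{cor_intro}
There is an absolute integer $C$ such that the positivity conjecture holds in each of the following cases:
\begin{itemize}
\item[(i)] $L$ is $C\delta$-very ample;
\item[(ii)] $\delta\ge C$ and $L$ is $\delta$-jet ample, for example a tensor product of $\delta$ very ample line bundles;
\item[(iii)] $\delta\ge C$ and $S$ is a toric, del Pezzo, Enriques or bielliptic surface.
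\end{itemize}
Moreover, for each $\delta$, the conjecture can fail for at most finitely many values of $(L^2,L\cdot K_S,K_S^2,c_2(S))$.
\end{cor}

We do not prove the conjecture in full: $\delta$-very ample line bundles with $h^0(K_S+L)<C\delta$ are not covered. We have not tried to compute $C$.

\subsection{Structure of the proof of Theorem \ref{thm_intro}}

In the spirit of Yang and Lee \cite{YL}, we study the zeros of $N^\delta_{S,L}(q)$. We show that they stay close to the two zeros of $N^1_{S,L}(q)$. By the Bogomolov--Miyaoka--Yau inequality, these two zeros lie in the sector $|\arg(-q)|\le\pi/3$, which is the sector governing log-concavity \cite{St}.

The zeros are located by a saddle point argument, which needs two inputs. The first is that $\log\sum_\delta N^\delta_{S,L}\,s^\delta$ is linear in the Chern numbers of $(S,L)$. G\"ottsche and Shende \cite{GS1} deduce this from a vanishing statement, which they conjecture in general and prove when $K_S$ is numerically trivial. We include a proof of the vanishing that we need.

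The second input, and the main step, is that this logarithm converges on a disc independent of $S$, $L$ and $|q|\le1$. More generally, we prove in Theorem \ref{thm_key} that the universal series of Ellingsrud, G\"ottsche and Lehn \cite{EGL} converge for all analytic multiplicative classes of $T_{S^{[n]}}$ and $L^{[n]}$. Their coefficients are sums over labeled graphs. A single term can be factorially large, but a volume estimate shows that such a term has factorially few labelings.

Related residue formulas appear in \cite{Ne,BS}, and the expansion into graphs is the Mayer expansion used by Nekrasov and Shatashvili \cite{NS} for equivariant integrals on $\C^2$. For the convergence of such equivariant series at fixed equivariant parameters, see \cite{ABT}.

\subsection{Floor diagrams}

The same method applies to the tropical refinement, far beyond the range in which universal formulas hold. Let $N^{d,\delta}_{\floor}(q)$ be the refined count of connected marked floor diagrams for $\PP^2$, of degree $d$ and genus $g=\binom{d-1}{2}-\delta$. We prove the following result (see Theorem \ref{thm_floor}).

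\begin{thm}\label{thm_floor_intro}
There is an absolute constant $C$ such that the coefficients of $N^{d,\delta}_{\floor}(q)$ are log-concave for $\delta\le d^2/C$.
\end{thm}

By \cite{B2}, the relative Gromov--Witten invariants $N_{g+j}$ of genus $g+j$ with $3d-1+g$ point conditions and insertion $(-1)^j\lambda_j$ satisfy
\begin{equation}
\sum_{j\ge0}N_{g+j}\,u^{2j}=N^{d,\delta}_{\floor}(e^{iu})\left(\frac{2\sin(u/2)}{u}\right)^{2g-2+3d}.
\end{equation}
In the range of Theorem \ref{thm_floor_intro}, our proof shows that every zero of this entire function outside $2\pi\Z$ lies within $O(\sqrt\delta/d)$ of $\pi\pm i\log(2+\sqrt3)+2\pi\Z$.

\subsection{Plan of the paper}

In \S\ref{section_refined}, we recall the definition of $N^\delta_{S,L}$ and study the case $\delta=1$. The vanishing result is proved in \S\ref{section_vanishing} and the convergence theorem in \S\ref{section_key}. We combine them in \S\ref{section_main} to prove Theorem \ref{thm_intro} and Corollary \ref{cor_intro}. Floor diagrams are treated in \S\ref{section_floor}, which does not use \S\ref{section_vanishing} or \S\ref{section_key}.

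\section{Refined invariants}\label{section_refined}

We define the refined invariants in \S\ref{section_def}, following \cite{GS1}. In \S\ref{section_chern}, we bound the Chern numbers of a surface with a very ample line bundle.

\subsection{Definition}\label{section_def}

Let $S$ be a connected smooth projective surface over $\C$, with canonical class $K$, and let $L$ be a line bundle on $S$. Put $p\coloneqq 1+(L^2+LK)/2$. The \emph{Chern numbers} of $(S,L)$ are $L^2$, $LK$, $K^2$ and $c_2=c_2(S)$. The line bundle $L$ is \emph{$k$-very ample} if $H^0(L)\to H^0(L|_Z)$ is onto for every subscheme $Z$ of length $k+1$. For a variety $Y$, let
\[
\chi_{-q}(Y)\coloneqq\sum_{a,k}(-1)^kq^a\dim\operatorname{gr}_F^aH^k_c(Y,\C)\,.
\]
We use the same notation for cohomology with coefficients in a variation of Hodge structure. We write $[x^k]F$ for the coefficient of $x^k$ in a series $F$.

Set
\begin{equation}
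\Pi(t)\coloneqq(1-t)(1-qt)\,,\qquad
\phi(x)\coloneqq\frac{1-e^{-(1-q)x}}{1-qe^{-(1-q)x}}\,,\qquad X(x)\coloneqq\frac{x}{\phi(x)}\,.
\end{equation}
The series $\phi\in\Q[q][[x]]$ is the solution of $\phi'=\Pi(\phi)$ with $\phi(0)=0$. The multiplicative class defined by $X$ computes $\chi_{-q}$ of smooth projective varieties. Let $l_1,\dots,l_n$ be the Chern roots of the tautological bundle $L^{[n]}$ on the Hilbert scheme $S^{[n]}$, and let
\begin{equation}\label{eq_D}
D\coloneqq\sum_{n\ge0}t^n\int_{S^{[n]}}X(T_{S^{[n]}})\prod_{i=1}^n\phi(x+l_i)\,,\qquad \cG\coloneqq\frac{D}{\Pi(t)^{p-1}}\,.
\end{equation}

\begin{defn}
In the variables $\tau\coloneqq t/\Pi(t)$ and $w\coloneqq\phi(x)$, write
\begin{equation}
\frac{\cG}{\Pi(w)}=\sum_{i,\delta\ge0}N^i_\delta\,\tau^iw^\delta\,,\qquad N^i_\delta\in\Q[q]\,.
\end{equation}
The \emph{refined invariant} is $N^\delta_{S,L}(q)\coloneqq N^\delta_\delta$.
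\end{defn}

\begin{lem}\label{lem_basic}
\begin{itemize}
\item[(i)] Let $L$ be $m$-very ample and let $\cC^{[n]}$ be the relative Hilbert schemes of the universal curve over a general $\PP^\delta\subset|L|$. Then
\begin{equation}\label{eq_geometric}
\sum_{n\ge0}\chi_{-q}(\cC^{[n]})\,t^n\equiv\Pi(t)^{p-1}\sum_{i\ge0}N^i_\delta\,\tau^i\pmod{t^{m+1}}\,.
\end{equation}
\item[(ii)] The series $\log\cG$ is a universal linear function of the Chern numbers.
\item[(iii)] We have $N^\delta_{S,L}(q)=q^{2\delta}N^\delta_{S,L}(q^{-1})$.
\end{itemize}
\end{lem}

\begin{proof}
For $n\le m$, the relative Hilbert scheme over $|L|$ is a projective bundle over $S^{[n]}$. By Bertini's theorem, $\cC^{[n]}$ is then the transverse zero locus of a section of $L^{[n]}\boxtimes\cO(1)$ on $S^{[n]}\times\PP^\delta$. So $\chi_{-q}(\cC^{[n]})$ is the residue at $x=0$ of $[t^n]D\cdot\phi(x)^{-\delta-1}dx$. Since $dx=dw/\Pi(w)$, this gives (i).

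Part (ii) is \cite[Theorem 4.2]{EGL}, as $p-1$ is linear in the Chern numbers.

Finally, the substitution $(q,x)\mapsto(q^{-1},qx)$ multiplies $\phi$ by $q$. As $\dim S^{[n]}=2n$, it follows that $D$, $\Pi(t)$ and $\Pi(w)$ are invariant under $(q,t,w)\mapsto(q^{-1},qt,qw)$. This gives (iii).
\end{proof}

\subsection{Chern numbers and the case $\delta=1$}\label{section_chern}

Assume that $L$ is very ample and set
\begin{equation}
P\coloneqq h^0(K+L)=\chi(\cO_S)+p-1\,,\qquad \mu\coloneqq c_2+L^2+4(p-1)\,.
\end{equation}
The number $\mu$ counts the singular members of a general pencil. The total space of such a pencil is the blow-up of $S$ at $L^2$ points, so \eqref{eq_geometric} gives
\begin{equation}\label{eq_N1}
N^1_{S,L}(q)=\chi_{-q}(S)+qL^2+(p-1)(1+q)^2=P+(\mu-2P)q+Pq^2\,.
\end{equation}

By the cone theorem, $K+L$ is nef unless $(S,L)$ is $(\PP^2,\cO(1))$, $(\PP^2,\cO(2))$ or a scroll. In these cases $K+L$ is negative on a covering family of curves, and $P=0$.

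\begin{lem}\label{lem_chern}
If $L$ is very ample and $K+L$ is nef, then
\begin{equation}
0<L^2\le12P\,,\qquad 3P\le\mu\le12P\,,
\end{equation}
and the Chern numbers of $(S,L)$ are bounded in absolute value by an absolute constant times $P$.
\end{lem}

\begin{proof}
Put $H\coloneqq K+L$. Then $H^2\ge0$ and $HL=2p-2\ge0$. We claim that
\begin{equation}\label{eq_bmy}
c_2\ge4(1-p)\,,\qquad 3c_2-K^2\ge4(1-p)\,.
\end{equation}
If $S$ is birationally ruled over a curve of genus $r\ge2$, both left-hand sides are at least $4(1-r)$, and $r\le p$ by the Lefschetz hyperplane theorem. For all other surfaces, both are nonnegative, by the classification of surfaces and the Bogomolov--Miyaoka--Yau inequality.

The first inequality in \eqref{eq_bmy} gives $\mu\ge L^2$. By Noether's formula,
\[
12P-\mu=H^2+2HL\,,\qquad 4(\mu-3P)=3c_2-K^2+4(p-1)+4L^2\,.
\]
Hence $3P\le\mu\le12P$, and $L^2$, $H^2$, $HL$ all lie in $[0,12P]$. The Chern numbers are universal linear combinations of $L^2$, $H^2$, $HL$ and $\mu$.
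\end{proof}

\section{A vanishing result}\label{section_vanishing}

In \S\ref{section_families}, we prove a vanishing result for families of integral curves by reducing it to a statement on lambda classes. In \S\ref{section_mult}, we deduce that the generating series of the refined invariants is multiplicative.

\subsection{Families of integral curves}\label{section_families}

Let $\cC\to B$ be a flat projective family of integral locally planar curves of arithmetic genus $p$, over a projective variety $B$ of dimension $\delta\le p-2$. We assume:
\begin{equation}\label{eq_regular}
\text{the locus of curves of geometric genus $h$ has dimension at most $h-(p-\delta)$.}
\end{equation}
In particular, all geometric genera are at least $2$. We stratify $B$ by connected locally closed subvarieties $W$ over which the normalizations of the fibers form a smooth family $\widetilde\cC_W\to W$.

\begin{lem}\label{lem_divisible}
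Let $Y$ be a connected smooth quasi-projective variety with a morphism to a stratum $W$. Let $\mathcal H$ be the variation of Hodge structure on $Y$ given by $H^1$ of the fibers of $\widetilde\cC_W$. Then
\begin{equation}\label{eq_poly_Y}
\sum_i(-t)^i\chi_{-q}(Y,\Lambda^i\mathcal H)
\end{equation}
is divisible by $(1-t)^{p-\delta}$.
\end{lem}

\begin{proof}
Let $Y'\to Y$ be a connected \'etale Galois cover, with group $G$, over which the curves have a level $3$ structure. Choose a smooth projective $G$-equivariant compactification $\overline Y$ of $Y'$, with normal crossing boundary $\partial$, such that $Y'\to B$ extends to $\overline Y$. The monodromy around $\partial$ is unipotent, and by \cite{dJO} the family of smooth curves extends to a stable curve $\Sigma\to\overline Y$. The extension is unique, so $G$ acts on it. Let $\E$ be its Hodge bundle. The canonical extension of $\mathcal H$ has Hodge graded pieces $\E^\vee$ in degree $0$ and $\E$ in degree $1$.

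The logarithmic de Rham complex twisted by $\cO(-\partial)$ computes compactly supported cohomology together with its Hodge filtration \cite{Sa}. So \eqref{eq_poly_Y} is the dimension of the $G$-invariant part of
\[
\chi\big(\overline Y,\ \Lambda_{-t}\E^\vee\otimes\Lambda_{-qt}\E\otimes\Lambda_{-q}\Omega^1_{\overline Y}(\log\partial)\otimes\cO(-\partial)\big)\,,
\]
where $\Lambda_a=\sum_ia^i\Lambda^i$. We compute the trace of each $\gamma\in G$ by the holomorphic Lefschetz formula \cite{AS}. It is enough to prove that, for each connected component $F$ of the fixed locus of $\gamma$, the equivariant Chern character
\begin{equation}\label{eq_ch}
\ch_\gamma(\Lambda_{-t}\E^\vee|_F)\in H^*(F,\C)[t]
\end{equation}
is divisible by $(1-t)^{p-\delta}$.

Let $z\in F$ and let $b$ be its image in $B$. We claim that $\Sigma_z$ has a component which is birational to $\cC_b$ and on which $\gamma$ acts trivially. Let $\zeta$ be a root of unity of the same order as $\gamma$. In local coordinates diagonalizing $\gamma$, a general monomial arc with suitable exponents gives a holomorphic disc $\alpha$ in $\overline Y$, not contained in $\partial$, with $\alpha(0)=z$ and $\alpha(\zeta s)=\gamma\alpha(s)$. The surfaces $\alpha^*\cC$ and $\alpha^*\Sigma$ are equivariantly bimeromorphic over the disc. The first is smooth at a general point of its central fiber $\cC_b$, and the action on this fiber is trivial. The second has only rational double points, so the non-rational curve $\cC_b$ is not contracted in it. This proves the claim.

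Let $r$ be the dimension of the image of $F$ in $B$, and let $h$ be the geometric genus of a general curve over this image. By \eqref{eq_regular}, $h-r\ge p-\delta$. Choose a generically finite surjection $F'\to F$, with $F'$ smooth and projective, over which $\Sigma$ is glued from families of pointed stable curves, one for each component of the general fiber. By the claim, one of these families has the normalization of $\cC_b$ as its general fiber and a trivial action of $\gamma$. Its Hodge bundle $\E_0$ is a rank $h$ subbundle of $\E|_{F'}$, as in the proof of \cite[Proposition 3.1]{B2}.

The bundle $\E_0$ is pulled back along a map $F'\to\overline M_h$ whose image has dimension at most $r$. So symmetric polynomials of degree greater than $r$ in its Chern roots $e_1,\dots,e_h$ vanish, and
\[
\ch(\Lambda_{-t}\E_0^\vee)=\prod_{j=1}^h\big((1-t)+t(1-e^{-e_j})\big)
\]
is divisible by $(1-t)^{h-r}$. This class is a factor of the pullback of \eqref{eq_ch} to $F'$. We conclude because $H^*(F,\C)\to H^*(F',\C)$ is injective.
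\end{proof}

\begin{prop}\label{prop_vanishing}
The series $\Pi(t)^{1-p}\sum_n\chi_{-q}(\cC^{[n]})t^n$ is a polynomial in $\tau$ of degree at most $\delta$.
\end{prop}

\begin{proof}
We use two known facts.
\begin{itemize}
\item[(a)] Let $\Gamma$ be a geometrically integral Gorenstein projective curve over a finite field $k$, of arithmetic genus $p$ and geometric genus $h$. Put $Z_\Gamma(t)\coloneqq\sum_n|\Gamma^{[n]}(k)|t^n$. Then $Z_\Gamma$ is the zeta function of the normalization times a polynomial of degree $2(p-h)$, and $Z_\Gamma(t)=(|k|t^2)^{p-1}Z_\Gamma(1/(|k|t))$ \cite{Ga,Yu}.
\item[(b)] A class in the Grothendieck group of complex varieties has $\chi_{-q}=0$ if, for some model over a finitely generated ring, all its point counts over finite fields vanish \cite{Ka}.
\end{itemize}
We spread out $\cC\to B$, the strata and the families $\widetilde\cC_W$ over one finitely generated ring. This gives models of all their relative Hilbert schemes. By (a) and (b), the series
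\[
f(t)\coloneqq\Pi(t)\sum_n\chi_{-q}(\cC^{[n]})t^n
\]
is a polynomial of degree at most $2p$, with $f(t)=(qt^2)^pf(1/(qt))$. So we can write $f=\sum_{i=0}^pf_i\,t^i\,\Pi(t)^{p-i}$ with $f_i\in\Q(q)$. To prove that $f_i=0$ for $i>\delta$, it suffices to show that $(1-t)^{p-\delta}$ divides $f$.

For each stratum $W$, define classes $A_k$ in the Grothendieck ring of varieties over $W$ by
\[
\sum_n[\cC_W^{[n]}]\,t^n=\Big(\sum_kA_kt^k\Big)\Big(\sum_n[\widetilde\cC_W^{[n]}]\,t^n\Big)\,.
\]
For $k>2p$, the fibers of $A_k$ have zero point count by (a), so $\chi_{-q}(A_k\cdot[\widetilde\cC_W^{[n]}])=0$ by (b). Each remaining $A_k$ is an integer combination of classes of varieties $Y\to W$ as in Lemma \ref{lem_divisible}. Hence $f$ is a finite $\Z[t]$-linear combination of series $\Pi(t)\sum_n\chi_{-q}(Y\times_W\widetilde\cC_W^{[n]})t^n$. By the Leray spectral sequence and Macdonald's description of the cohomology of symmetric products, such a series is equal to \eqref{eq_poly_Y}. The result follows from Lemma \ref{lem_divisible}.
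\end{proof}

\subsection{Multiplicativity}\label{section_mult}

The following deduction is the one made in \cite{GS1}.

\begin{cor}\label{cor_mult}
For every $(S,L)$, we have
\begin{equation}\label{eq_mult}
\log\sum_{\delta\ge0}N^\delta_{S,L}\,s^\delta=\sum_{n\ge1}s^n\,[\tau^nw^n]\log\cG\,.
\end{equation}
In particular, this series is a universal linear function of the Chern numbers.
\end{cor}

\begin{proof}
Let $R\coloneqq\Q[q][[w,\tau w]]$, and fix $m$. Let $(S,L)$ be $(\PP^2,\cO(d))$ or $(\PP^1\times\PP^1,\cO(a,b))$, with $d,a,b$ large. For $\delta\le m$, a general $\PP^\delta\subset|L|$ contains only integral curves. It satisfies \eqref{eq_regular}, by \cite[Proposition 2.1]{KST} applied to its general linear subspaces. By Proposition \ref{prop_vanishing} and Lemma \ref{lem_basic}(i), we have $N^i_\delta=0$ for $\delta<i\le m$. So $\cG$, and hence $\log\cG$, lies in $R$ modulo $(\tau^{m+1},w^{m+1})$.

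The Chern numbers of these pairs span $\Q^4$. By Lemma \ref{lem_basic}(ii), and as $m$ is arbitrary, $\log\cG\in R$ for every $(S,L)$. We obtain \eqref{eq_mult} by applying the ring homomorphism $R\to\Q[q][[s]]$ given by $w\mapsto0$ and $\tau w\mapsto s$.
\end{proof}

\section{The key estimate}\label{section_key}

For power series $f(z)$ and $g(z)$ with constant term $1$, we use the same letters for the associated multiplicative classes, and we define numbers $J_n$ by
\begin{equation}
\sum_{n\ge1}J_nt^n\coloneqq\log\sum_{n\ge0}t^n\int_{S^{[n]}}f(T_{S^{[n]}})\,g(L^{[n]})\,.
\end{equation}

\begin{thm}\label{thm_key}
Fix $(S,L)$ and $r,A>0$. There is a constant $C$ such that $|J_n|\le C^n$ for all $n$, whenever $\log f$ and $\log g$ are holomorphic and bounded by $A$ on the disc $|z|\le r$.
\end{thm}

We write $J_n$ as a sum over graphs in \S\ref{section_graphs} and prove Theorem \ref{thm_key} in \S\ref{section_volume}. We apply it to the refined invariants in \S\ref{section_convergence}.

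\subsection{A sum over graphs}\label{section_graphs}

Let $z_1,\dots,z_n$ be formal variables. For $i<j$, we expand negative powers of $z_j-z_i$ as
\begin{equation}\label{eq_expand}
(z_j-z_i)^{-m}=\sum_{k\ge0}\binom{k+m-1}{k}z_i^kz_j^{-k-m}\,,
\end{equation}
and we write $\CT$ for the constant term in all the variables.

\begin{lem}\label{lem_graphs}
There are series $U\in H^{\mathrm{even}}(S,\C)[[z]]$ and $V\in H^{\mathrm{even}}(S,\C)((z))$ such that
\begin{equation}\label{eq_graphs}
n!\,J_n=\sum_\Gamma\int_Sc_2^{\,b_1(\Gamma)}\CT\prod_{i=1}^nU(z_i)\prod_{\substack{\{i,j\}\in\Gamma\\ i<j}}V(z_j-z_i)\,,
\end{equation}
where $\Gamma$ runs over the connected simple graphs on $\{1,\dots,n\}$ with first Betti number $b_1(\Gamma)\le1$. The coefficient of $z^{-m}$ in $V$ lies in $H^{\ge2(m-2)}(S,\C)$. Under the assumption of Theorem \ref{thm_key}, $U$ and $z^4V$ are holomorphic and bounded on $|z|\le r/2$, with a bound depending only on $S$, $L$, $r$ and $A$.
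\end{lem}

\begin{proof}
We recall the recursion of \cite[\S\S1--2]{EGL}. Let $\cO_n$ be the structure sheaf of the universal subscheme in $S^{[n]}\times S$, and let $I_n=1-\cO_n$ in $K$-theory. The nested Hilbert scheme $S^{[n,n+1]}$ has a map of degree $n+1$ to $S^{[n+1]}$, a map $\sigma$ to $S^{[n]}\times S$, and a line bundle $\mathcal L$ with
\begin{equation}\label{eq_push}
\sigma_*c_1(\mathcal L)^k=(-1)^kc_k(\cO_n)\,.
\end{equation}
Let $\Delta\subset S\times S$ be the diagonal. Omitting pullbacks, we have
\begin{align*}
\cO_{n+1}&=\cO_n+\mathcal L\cdot\cO_\Delta\,,\qquad L^{[n+1]}=L^{[n]}+\mathcal L\cdot L\,,\\
T_{S^{[n+1]}}&=T_{S^{[n]}}+\mathcal L\cdot I_n^\vee+\mathcal L^{-1}\cdot I_n\cdot K^{-1}-(1-T_S+K^{-1})\,,
\end{align*}
where the first identity holds on $S^{[n,n+1]}\times S$.

By \eqref{eq_push}, pushing forward along $\sigma$ amounts to replacing $c_1(\mathcal L)$ by a variable $z$, multiplying by $\sum_k(-z)^{-k}c_k(\cO_n)$, and taking the constant term. We apply this $n$ times, using the variable $z_j$ to pass from $S^{[j]}$ to $S^{[j-1]}\times S$. As $\cO_\Delta$ has rank $0$ and $\cO_\Delta^\vee=\cO_\Delta\cdot K^{-1}$, we obtain
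\begin{equation}\label{eq_iterated}
n!\int_{S^{[n]}}f(T_{S^{[n]}})\,g(L^{[n]})=\int_{S^n}\CT\prod_iU_i(z_i)\prod_{i<j}W_{ij}(z_j-z_i)\,.
\end{equation}
Here the subscripts denote pullback from factors of $S^n$, and
\begin{align*}
U(z)&\coloneqq\frac{f(z)\,f(-z-K)\,f(T_S)}{f(-K)}\,g(z+L)\,,\\
W(z)&\coloneqq\frac{\sum_k(-z)^{-k}c_k(\cO_\Delta)}{f\big((e^z+e^{-z})\cdot\cO_\Delta^\vee\big)}\,,
\end{align*}
where $e^z$ stands for a formal line bundle with first Chern class $z$.

By Grothendieck--Riemann--Roch, $\ch(\cO_\Delta)$ and $\ch(\cO_\Delta^\vee)$ lie in the ideal $\Delta_*H^*(S)$. So $W=1+\Delta_*V$ for a unique series $V$. Give $z$ degree $1$ and $H^{2k}$ degree $k$. Then $W$ has only terms of nonnegative degree, which gives the statement on the poles of $V$. The coefficients of $U$ and $z^4V$ in a basis of $H^*(S)$ are polynomials in $z$, $f(\pm z)$, $g(z)$, and finitely many derivatives of $\log f$ and $\log g$ at $\pm z$ and $0$. They are therefore bounded by Cauchy's estimates.

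Finally, we expand $\prod_{i<j}W_{ij}$ in \eqref{eq_iterated} as a sum over simple graphs. The contribution of a graph is the product of the contributions of its connected components, so the logarithm is given by the connected graphs. For a connected graph $\Gamma$, the product of the diagonal classes of the edges is the pushforward of $c_2^{\,b_1(\Gamma)}$ from the small diagonal. It vanishes if $b_1(\Gamma)\ge2$.
\end{proof}

\subsection{Constant terms and volumes}\label{section_volume}

The constant terms in \eqref{eq_graphs} can be factorially large. The following lemma shows that this happens only for orientations of $\Gamma$ that are induced by few orderings of the vertices.

Let $\Gamma$ be a connected graph on $\{1,\dots,n\}$ with $b_1(\Gamma)\le1$, and let $o$ be an acyclic orientation of $\Gamma$. We use the expansion \eqref{eq_expand} for every edge $i\to j$. The proportion of the total orders on the vertices that induce $o$ is the volume of
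\[
\mathcal P_o\coloneqq\{y\in[0,1]^n\ |\ y_i<y_j\text{ for every edge }i\to j\}\,.
\]

\begin{lem}\label{lem_volume}
Let $m_e\in\{0,\dots,4\}$ be integers indexed by the edges, such that $\sum_e\max(m_e-2,0)\le2$. Then, for every $a\in\Z_{\ge0}^n$,
\begin{equation}\label{eq_volume}
0\le\vol(\mathcal P_o)\cdot\CT\Big(z^a\prod_{e\colon i\to j}(z_j-z_i)^{-m_e}\Big)\le(4n+1)^4\,15^n\,.
\end{equation}
\end{lem}

\begin{proof}
By homogeneity, we can assume that $\sum_ia_i=\sum_em_e$. This number is at most $4n$. The constant term is a sum over the families of integers $k_e\ge0$ such that, at every vertex $i$,
\begin{equation}\label{eq_flow}
\sum_{e\text{ leaving }i}k_e-\sum_{e\text{ entering }i}k_e=\sum_{e\text{ entering }i}m_e-a_i\,.
\end{equation}
So $(k_e)$ is a flow on an acyclic graph with total supply at most $4n$, and each $k_e$ is at most $4n$. Fix a spanning tree $\Gamma_0$. The flow is determined by its value on the edge outside $\Gamma_0$, if there is one. Hence there are at most $4n+1$ flows. The contribution of a flow is
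\begin{equation}\label{eq_weight}
\prod_e\binom{k_e+m_e-1}{k_e}\le(4n+1)^3\prod_{e\in\Gamma_0}(k_e+1)\,.
\end{equation}

Fix a flow. For $y\in\mathcal P_o$, multiplying \eqref{eq_flow} by $y_i$ and summing over $i$ gives
\[
\sum_{e\colon i\to j}k_e(y_j-y_i)\le\sum_ia_iy_i\le4n\,.
\]
All the differences $y_j-y_i$ lie in $[0,1]$, so $\sum_{e\in\Gamma_0}(k_e+1)(y_j-y_i)\le5n$. The coordinate $y_1$ and the $n-1$ differences along the edges of $\Gamma_0$ form a unimodular system of coordinates. Comparing with the volume of a simplex, we get
\[
\vol(\mathcal P_o)\le\frac{(5n)^{n-1}}{(n-1)!\,\prod_{e\in\Gamma_0}(k_e+1)}\le\frac{15^n}{\prod_{e\in\Gamma_0}(k_e+1)}\,.
\]
We multiply by \eqref{eq_weight} and sum over the flows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_key}]
The term of $\Gamma$ in \eqref{eq_graphs} depends on the order of the vertices only through the induced orientation $o$. Call it $J(\Gamma,o)$. Averaging over the $n!$ relabelings of the vertices gives
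\[
J_n=\frac1{n!}\sum_\Gamma\sum_o\vol(\mathcal P_o)\,J(\Gamma,o)\,.
\]
By Cayley's formula, there are at most $n^n\le3^nn!$ graphs $\Gamma$. Each has at most $2^n$ orientations. So it is enough to bound $\vol(\mathcal P_o)|J(\Gamma,o)|$ exponentially in $n$.

For each edge $e$, choose in $V$ either the regular part, and put $m_e=0$, or the term in $z^{-m_e}$ with $1\le m_e\le4$. There are at most $5^n$ choices. By Lemma \ref{lem_graphs}, a choice contributes zero unless $\sum_e\max(m_e-2,0)\le2$.

After removing the factors $(z_j-z_i)^{-m_e}$, we are left with a product of at most $2n$ power series. Only its homogeneous part of degree $\sum_em_e\le4n$ contributes to the constant term. Fix a submultiplicative norm on $H^*(S,\C)$. Each of these power series converges absolutely when all $|z_i|$ equal $r/8$, with a uniform bound. So the norms of the coefficients of this homogeneous part have sum at most $C_1^n$, with $C_1$ depending only on $S$, $L$, $r$ and $A$. We conclude by applying Lemma \ref{lem_volume} to each monomial.
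\end{proof}

\subsection{Convergence of the series of refined invariants}\label{section_convergence}

\begin{cor}\label{cor_convergence}
There are absolute constants $\rho,A>0$ such that, for all $(S,L)$ and all $|q|\le1$, the series $\log\sum_\delta N^\delta_{S,L}(q)s^\delta$ is holomorphic on $|s|\le\rho$ and bounded there by $A(|L^2|+|LK|+|K^2|+|c_2|)$.
\end{cor}

\begin{proof}
By Corollary \ref{cor_mult}, it suffices to treat four pairs with linearly independent Chern numbers. So we can fix $(S,L)$.

Choose $r>0$ such that $\phi$ is holomorphic and $|\phi(x)/x-1|\le1/2$ for $|x|\le3r$ and $|q|\le1$. For $|x|=2r$, we apply Theorem \ref{thm_key} to $f=X$ and $g(z)=\phi(x+z)/\phi(x)$. Then $[t^n]\log D=\phi(x)^nJ_n$ is bounded by $C^n$, uniformly in $x$ and $q$. This coefficient is a polynomial in $\phi(x)$ and its derivatives, so the bound holds for all $|x|\le2r$ by the maximum principle.

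The changes of variables $t\mapsto\tau$ and $x\mapsto w$ are invertible near $0$, uniformly for $|q|\le1$. Hence $\log\cG$ is holomorphic and uniformly bounded on a fixed polydisc in $(\tau,w)$. By Cauchy's estimates, the coefficients in \eqref{eq_mult} grow at most exponentially.
\end{proof}

\section{Main result: positivity from the location of zeros}\label{section_main}

In \S\ref{section_saddle}, we give a criterion for a Taylor coefficient to be nonzero. In \S\ref{section_zeros}, we turn it into a criterion for positivity and log-concavity, which we apply to the refined invariants in \S\ref{section_proof}.

\subsection{A saddle point lemma}\label{section_saddle}

\begin{lem}\label{lem_saddle}
There is an absolute constant $\epsilon>0$ with the following property. Let $R$ be holomorphic on $|s|\le\rho$, with $|R(s)|\le M|s|^2$. Let $a\in\C$ and $\delta\in\Z_{\ge1}$ satisfy
\[
4\delta\le\rho|a|\,,\qquad M\delta\le\epsilon|a|^2\,.
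\]
Then $[s^\delta]e^{as+R(s)}\ne0$. This coefficient is positive if $a>0$ and $R$ has real coefficients.
\end{lem}

\begin{proof}
Put $\eta\coloneqq M\delta/|a|^2$ and $s=\delta\zeta/a$. Then $as+R(s)=\delta(\zeta+r(\zeta))$, with $|r(\zeta)|\le\eta|\zeta|^2$ for $|\zeta|\le4$. If $\epsilon$ is small, Rouch\'e's theorem gives $\zeta_0=1+O(\eta)$ such that $\zeta_0(1+r'(\zeta_0))=1$. By Cauchy's formula on the circle through $\zeta_0$, our coefficient is a nonzero multiple of
\[
I\coloneqq\frac1{2\pi}\int_{-\pi}^\pi e^{\delta\psi(\theta)}d\theta\,,\qquad
\psi(\theta)\coloneqq\zeta_0(e^{i\theta}-1)+r(\zeta_0e^{i\theta})-r(\zeta_0)-i\theta\,.
\]
Let $I_0$ be the same integral for $\psi_0(\theta)\coloneqq e^{i\theta}-1-i\theta$. Then $I_0=\delta^\delta e^{-\delta}/\delta!\ge1/(3\sqrt\delta)$.

The function $\psi-\psi_0$ and its first derivative vanish at $0$, and its second derivative is $O(\eta)$. So $\psi-\psi_0=O(\eta\theta^2)$. As $\operatorname{Re}\psi_0\le-\theta^2/5$ on $[-\pi,\pi]$, for small $\epsilon$ we get
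\[
|I-I_0|=O\Big(\int_{-\pi}^\pi\eta\,\delta\theta^2e^{-\delta\theta^2/6}d\theta\Big)=O(\eta/\sqrt\delta)\,.
\]
Hence $I\ne0$ if $\epsilon$ is small enough.

For the last statement, replace $R$ by $\lambda R$ with $0\le\lambda\le1$. The coefficient is real, never vanishes, and equals $a^\delta/\delta!$ for $\lambda=0$.
\end{proof}

\subsection{Zeros and coefficients}\label{section_zeros}

\begin{prop}\label{prop_zeros}
For all $\rho,A>0$ there is a constant $C$ with the following property. Let $1\le b\le10$ and $1\le\delta\le P/C$. Let $Q$ be a real polynomial with $Q(q)=q^{2\delta}Q(q^{-1})$. Assume that for every $|q|\le1$ we have $Q(q)=[s^\delta]e^{F_q(s)}$, where $F_q$ is holomorphic and bounded by $AP$ on $|s|\le\rho$, $F_0$ has real coefficients, and
\[
F_q(s)=P(1+bq+q^2)\,s+O(s^2)\,.
\]
Then $Q$ has degree $2\delta$, and its coefficients are positive and log-concave. Every zero of $Q$ with $|q|\le1$ satisfies
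\begin{equation}\label{eq_zeros}
|1+bq+q^2|\le C_0\sqrt{\delta/P}\,,
\end{equation}
where $C_0$ depends only on $\rho$ and $A$.
\end{prop}

\begin{proof}
Put $a\coloneqq P(1+bq+q^2)$. By Cauchy's estimate and the Schwarz lemma, $|F_q(s)-as|\le M|s|^2$ with $M=2AP/\rho^2$. Since $\delta\le P$, both conditions of Lemma \ref{lem_saddle} hold as soon as $|a|>C_0\sqrt{\delta P}$, for a suitable $C_0$. This proves \eqref{eq_zeros}. For $C>C_0^2$, it also shows that $Q(0)>0$. By symmetry, $Q$ has degree $2\delta$ and a positive leading coefficient.

The two roots of $1+bq+q^2$ are inverse to each other and have modulus in $[1/10,10]$. By \eqref{eq_zeros} and the symmetry of $Q$, all the zeros of $Q$ lie within any prescribed distance of these roots, uniformly in $b$, once $C$ is large enough.

Call a polynomial \emph{good} if its coefficients are positive and log-concave. A product of good polynomials is good \cite{St}. The square and the cube of $1+q+q^2$ have coefficients
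\[
(1,2,3,2,1)\qquad\text{and}\qquad(1,3,6,7,6,3,1)\,,
\]
which are strictly log-concave. So there is $\epsilon_0\in(0,1/2)$ such that a monic real polynomial of degree $4$ or $6$ is good if all its zeros lie within $\epsilon_0$ of $\{e^{\pm2\pi i/3}\}$. Choose $b_0>1$ such that the roots of $1+bq+q^2$ lie within $\epsilon_0/2$ of $\{e^{\pm2\pi i/3}\}$ for $1\le b\le b_0$.

Assume first that $b\le b_0$. If $\delta=1$, then $Q=P(1+bq+q^2)$ is good because $b\ge1$. If $\delta\ge2$, we group the $\delta$ pairs of conjugate zeros of $Q$ in twos and threes. For $C$ large, this writes $Q$ as a product of good polynomials.

Assume now that $b\ge b_0$. The roots of $1+bq+q^2$ then lie in a fixed compact subset of the open sector $|\arg(-q)|<\pi/3$. For $C$ large, all the zeros of $Q$ lie in this sector. So the monic real irreducible factors of $Q$ have the form $q+r$ or $q^2+2rq\cos\theta+r^2$, with $r>0$ and $0<\theta<\pi/3$. All of these are good.
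\end{proof}

\subsection{Main result}\label{section_proof}

\begin{thm}\label{thm_main}
There are absolute constants $C$ and $C_0$ with the following property. Let $L$ be a very ample line bundle on a smooth projective surface $S$, let $P=h^0(K+L)$, and assume that $1\le\delta\le P/C$. Then $N^\delta_{S,L}(q)$ has degree $2\delta$, and its coefficients are positive and log-concave. Each of its zeros with $|q|\le1$ satisfies
\[
|N^1_{S,L}(q)|\le C_0\sqrt{\delta P}\,.
\]
\end{thm}

\begin{proof}
As $P>0$, the class $K+L$ is nef. By \eqref{eq_N1} and Lemma \ref{lem_chern}, we have $N^1_{S,L}=P(1+bq+q^2)$ with $b=\mu/P-2\in[1,10]$. Let $F_q(s)\coloneqq\log\sum_kN^k_{S,L}(q)s^k$. By Corollary \ref{cor_convergence} and Lemma \ref{lem_chern}, $F_q$ is bounded by an absolute constant times $P$ on a disc of absolute radius. The symmetry of $N^\delta_{S,L}$ is Lemma \ref{lem_basic}(iii). So Proposition \ref{prop_zeros} applies.
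\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_intro}]
We can assume that $\delta\ge1$. Let $C_1$ be the constant $C$ of Theorem \ref{thm_main}. A $k$-very ample line bundle has degree at least $k$ on every curve. In cases (i)--(iii), taking $C\ge3$, it follows that $K+L$ is nef. By Lemma \ref{lem_chern}, it is then enough to show that $L^2\ge12C_1\delta$.

In case (i), we have $L^2\ge C\delta$. In the other cases, we show that $L^2\ge\delta^2/9$.
\begin{itemize}
\item If $L$ is $\delta$-jet ample, its Seshadri constants are at least $\delta$, so $L^2\ge\delta^2$. On a toric surface, $\delta$-very ample implies $\delta$-jet ample \cite{DR}.
\item On a del Pezzo surface, the cone of curves is generated by curves of anticanonical degree at most $3$. So $3L+\delta K$ is nef, and $9L^2\ge\delta^2K^2\ge\delta^2$.
\item On an Enriques surface, there is a nonzero effective divisor $F$ with $(LF)^2\le L^2$ \cite[\S2.7]{CD}.
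\item On a bielliptic surface, the fibers $F_1$, $F_2$ of the two elliptic fibrations span $H^2(S,\Q)$, and $F_1F_2\le9$. So $L^2=2(LF_1)(LF_2)/(F_1F_2)\ge2\delta^2/9$.
\end{itemize}
Any integer $C\ge\max(3,108\,C_1)$ therefore works.

Finally, fix $\delta$ and assume that the conjecture fails for $(S,L)$. If $K+L$ is nef, then $P<C_1\delta$, and the Chern numbers are bounded by Lemma \ref{lem_chern}. Otherwise, $(S,L)$ is $(\PP^2,\cO(1))$, $(\PP^2,\cO(2))$ or a scroll. A scroll is not a counterexample: it forces $\delta=1$, and then $N^1_{S,L}=\mu q$ with $\mu\ge0$.
\end{proof}

\section{Application to refined floor diagrams of $\PP^2$}\label{section_floor}

In \S\ref{section_floor_series}, we express the refined counts of floor diagrams as a coefficient of an explicit product. We bound the logarithm of their generating series in \S\ref{section_floor_bound}, and pass to connected diagrams in \S\ref{section_connected}. In this section, all implied constants are absolute.

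\subsection{A generating series}\label{section_floor_series}

We follow the conventions of \cite[\S2]{B2}, except that we allow disconnected graphs. A \emph{floor diagram} of degree $d$ is an acyclic oriented graph with $d$ vertices and positive integer weights on the edges. It has $d$ unbounded edges, all incoming and of weight $1$, and at each vertex the total incoming weight exceeds the total outgoing weight by $1$. A \emph{marking} is a total order on the set of all vertices and edges, compatible with the orientation. We consider marked diagrams up to isomorphism.

For a marked diagram $\fD$ with $n(\fD)$ vertices and edges in total, put
\[
\delta(\fD)\coloneqq\frac{d(d+3)}2-n(\fD)\,,\qquad m_\fD(q)\coloneqq\prod_e[w_e]_q^2\,,\qquad[w]_q\coloneqq\frac{q^{w/2}-q^{-w/2}}{q^{1/2}-q^{-1/2}}\,.
\]
Then $N^{d,\delta}_{\floor}(q)$ is the sum of $m_\fD(q)$ over the connected marked diagrams of degree $d$ with $\delta(\fD)=\delta$. Summing over all marked diagrams of degree $d$, connected or not, we define
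\[
Z_d(s)\coloneqq\sum_\fD m_\fD(q)\,(qs)^{\delta(\fD)}\,,\qquad Z_0\coloneqq1\,.
\]

The following encoding is a variant of the long-edge graphs of \cite{BCK}, whose refined version is studied in \cite{GK}. Number the vertices $1,\dots,d$ from the last to the first. Let \emph{gap} $i$ be the interval of the marking between vertex $i$ and the vertex before it, gap $d$ being the initial interval. The edges crossing gap $i$ have total weight $i$. The \emph{type} of an edge is $e=(a,b,w)$, where $a,\dots,b$ are the gaps that it crosses and $w$ is its weight. The possible types are those with $1\le a\le b\le d$ and $w\ge1$, where $w=1$ if $b=d$. Put $\delta(e)\coloneqq w(b-a+1)-1$. Then
\begin{equation}\label{eq_delta_sum}
\delta(\fD)=\sum_e\delta(e)\ge0\,.
\end{equation}
As $\delta(e)\ge w-1$, the expression $q^{\delta(e)}[w]_q^2$ is a polynomial in $q$, bounded by $w^2$ for $|q|\le1$.

A marked diagram amounts to the choice, for each gap, of the ordered list of the types of the edges that the marking places in this gap. The only constraints are that each edge crosses the gap in which it is placed, and that the total weight crossing gap $i$ is $i$. Therefore
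\begin{equation}\label{eq_product}
Z_d(s)=[z_1z_2^2\cdots z_d^d]\prod_{i=1}^d\frac1{1-u_i(z)}\,,
\end{equation}
where
\[
u_i(z)\coloneqq\sum_{\substack{e=(a,b,w)\\ a\le i\le b}}[w]_q^2\,(qs)^{\delta(e)}(z_a\cdots z_b)^w\,.
\]
Taking the coefficient of $s$ in \eqref{eq_product}, we find
\begin{equation}\label{eq_Z1}
[s]Z_d=\binom{d-1}2(1+q)^2+(d^2-1)\,q\,.
\end{equation}

\subsection{A zero-free disc}\label{section_floor_bound}

\begin{prop}\label{prop_disc}
There is an absolute $\rho>0$ such that $Z_d(s)\ne0$ for $|q|\le1$ and $|s|\le\rho$. In this region, $\log Z_d-\log Z_{d-1}=O(d)$, and so $\log Z_d=O(d^2)$.
\end{prop}

\begin{proof}
Write $u_i=z_i+\varepsilon_i(z)=z_ie^{\lambda_i(z)}$. For $k\ge1$, at most $(k+1)^2$ types with $\delta(e)=k$ contribute to $\varepsilon_i$. Each gives a monomial of degree $k+1$, divisible by $z_i$, in the variables $z_j$ with $|j-i|\le k$. Its coefficient is bounded by $(k+1)^2\rho^k$. So, for small $\rho$, on the polydisc $|z_j|\le5$ we have
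\begin{equation}\label{eq_local}
\begin{gathered}
\varepsilon_i,\ \lambda_i=O(\rho)\,,\qquad\partial_j\varepsilon_i,\ \partial_j\lambda_i=O(\rho\,4^{-|i-j|})\,,\\
\partial_j\partial_l\varepsilon_i=O(\rho\,4^{-|i-j|-|i-l|})\,.
\end{gathered}
\end{equation}
For small $\rho$, the map $\varepsilon$ is $\frac12$-Lipschitz for the $\ell^\infty$ and $\ell^1$ norms. Hence $z\mapsto u$ has a holomorphic inverse on a neighborhood of the polydisc $|u_j|\le4$. Let $\varepsilon'$ be the Jacobian matrix of $\varepsilon$. By the Neumann series, the entries of $(1+\varepsilon')^{-1}$ are $O(2^{-|i-j|})$.

We change variables in the residue \eqref{eq_product}, as in the Lagrange--Good inversion formula \cite{Go}. This gives
\[
Z_d=[u_1u_2^2\cdots u_d^d]\frac{e^{\Phi_d(u)}}{\prod_i(1-u_i)}\,,\qquad
\Phi_d\coloneqq\sum_i(i+1)\lambda_i-\operatorname{tr}\log(1+\varepsilon')\,.
\]
By \eqref{eq_local}, $\partial\Phi_d/\partial z_j=O(\rho j)$, and so $\partial\Phi_d/\partial u_j=O(\rho j)$. We choose $\rho$ such that $|\partial\Phi_d/\partial u_j|\le j/10$ on the polydisc of radius $4$.

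For a function $h$ holomorphic on $|u|\le4$, we have
\[
[u^j]\frac{h(u)}{1-u}=h(1)+\frac1{2\pi\sqrt{-1}}\oint_{|u|=4}\frac{h(u)\,du}{u^{j+1}(1-u)}\,,
\]
and the last term is bounded by $\frac134^{-j}\max|h|$. We apply this in each variable. Moving $u_j$ from $1$ to the circle $|u_j|=4$ changes $\Phi_d$ by at most $j/2$. With $\mathbf 1=(1,\dots,1)$, we obtain
\[
\big|Z_d\,e^{-\Phi_d(\mathbf 1)}-1\big|\le\prod_{j\ge1}\Big(1+\frac{4^{-j}e^{j/2}}3\Big)-1\le e^{1/3}-1<\frac12\,.
\]
So $Z_d\ne0$, and $\log Z_d=\Phi_d(\mathbf 1)+O(1)$.

It remains to compare $\Phi_d(\mathbf 1)$ and $\Phi_{d-1}(\mathbf 1)$. For $i\le d-1$, the functions $\varepsilon_i$ in degrees $d$ and $d-1$ differ only by types with $b\ge d-1$. So they differ by $O(4^{i-d})$, and the same holds for $\lambda_i$. By the Lipschitz property, the first $d-1$ coordinates of the two solutions of $u(z)=\mathbf 1$ differ by $O(1)$ in $\ell^1$ norm. By \eqref{eq_local}, so do the two vectors $(\lambda_i)_{i\le d-1}$ at these solutions. Hence the two sums $\sum_i(i+1)\lambda_i$ differ by $O(d)$. Each of the two traces is also $O(d)$.
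\end{proof}

\subsection{Connected diagrams}\label{section_connected}

\begin{thm}\label{thm_floor}
There is an absolute constant $C$ such that, for $1\le\delta\le d^2/C$, the polynomial $q^\delta N^{d,\delta}_{\floor}(q)$ has degree $2\delta$ and positive log-concave coefficients. All its zeros lie within $O(\sqrt\delta/d)$ of $-2\pm\sqrt3$.
\end{thm}

\begin{proof}
We can assume that $d\ge5$. Put $n\coloneqq d(d+3)/2-\delta$. Call a connected component of a diagram \emph{small} if it has at most $d/2$ vertices. A diagram of degree $d$ is connected if and only if it has no small component. For a disjoint union of diagrams $\fD_1$ and $\fD_2$ of degrees $d_1$ and $d_2$, we have
\begin{equation}\label{eq_union}
\delta(\fD_1\sqcup\fD_2)=\delta(\fD_1)+\delta(\fD_2)+d_1d_2\,.
\end{equation}
So inclusion-exclusion over sets of small components gives
\[
q^\delta N^{d,\delta}_{\floor}(q)=[s^\delta]\,\widetilde Z(s)\,,\qquad\widetilde Z\coloneqq Z_d+\sum_{k=1}^dE_k\,Z_{d-k}\,,
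\]
where
\[
E_k(s)\coloneqq\sum_\fD(-1)^{b_0(\fD)}\binom n{n(\fD)}m_\fD(q)\,(qs)^{\delta(\fD)+k(d-k)}\,.
\]
Here $\fD$ runs over the marked diagrams of degree $k$ all of whose components are small, and $b_0(\fD)$ is the number of components. The binomial coefficient counts the positions of $\fD$ in the marking.

We bound $E_k$ for $|q|\le1$ and $|s|\le1$, using three estimates.
\begin{itemize}
\item If the components of $\fD$ have degrees $k_j\le d/2$, then \eqref{eq_delta_sum} and \eqref{eq_union} give
$\delta(\fD)+k(d-k)\ge\frac12\sum_jk_j(d-k_j)\ge kd/4$.
\item As $n\le2d^2$ and $n(\fD)\le2k^2$, we have $\binom n{n(\fD)}\le(3d^2/k^2)^{2k^2}=e^{O(kd)}$.
\item The sum of $|q^{\delta(\fD)}m_\fD(q)|$ over all marked diagrams of degree $k$ is at most the value of $Z_k$ at $q=s=1$. This value is $e^{O(k^2)}$. Indeed, the product in \eqref{eq_product} then has nonnegative coefficients, and it is at most $2^k$ when all the $z_i$ equal a small absolute constant.
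\end{itemize}
By Proposition \ref{prop_disc}, $|Z_{d-k}/Z_d|\le e^{O(kd)}$ for $|s|\le\rho$. So there is an absolute constant $C_1$ such that
\[
|E_kZ_{d-k}/Z_d|\le(C_1|s|^{1/4})^{kd}\,.
\]
After decreasing $\rho$, we get $|\widetilde Z/Z_d-1|\le1/2$. Hence $F_q\coloneqq\log\widetilde Z$ is holomorphic on $|s|\le\rho$ and bounded by $O(d^2)$.

As $d\ge5$, each $E_k$ is divisible by $s^2$. So \eqref{eq_Z1} gives
\[
F_q(s)=P(1+bq+q^2)s+O(s^2)\,,\qquad P=\binom{d-1}2\,,\quad b=4+\frac6{d-2}\,.
\]
Since $N^{d,\delta}_{\floor}$ is invariant under $q\mapsto q^{-1}$, Proposition \ref{prop_zeros} applies and gives the first statement. The roots of $1+bq+q^2$ are $-2\pm\sqrt3+O(1/d)$, so the second statement follows from \eqref{eq_zeros} and the same symmetry.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABT} P.~Arnaudo, G.~Bonelli and A.~Tanzini, \emph{On the convergence of Nekrasov functions}, arXiv:2212.06741.

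\bibitem{AS} M.~F.~Atiyah and I.~M.~Singer, \emph{The index of elliptic operators.~III}, Ann. of Math. 87 (1968).

\bibitem{BS} G.~B\'erczi and A.~Szenes, \emph{Multiple-point residue formulas for holomorphic maps}, arXiv:2112.15502.

\bibitem{BCK} F.~Block, S.~J.~Colley and G.~Kennedy, \emph{Computing Severi degrees with long-edge graphs}, Bull. Braz. Math. Soc. 45 (2014).

\bibitem{BG} F.~Block and L.~G\"ottsche, \emph{Refined curve counting with tropical geometry}, Compos. Math. 152 (2016), arXiv:1407.2901.

\bibitem{B1} P.~Bousseau, \emph{Tropical refined curve counting from higher genera and lambda classes}, Invent. Math. 215 (2019).

\bibitem{B2} P.~Bousseau, \emph{Refined floor diagrams from higher genera and lambda classes}, Selecta Math. 27 (2021).

\bibitem{BM} E.~Brugall\'e and G.~Mikhalkin, \emph{Floor decompositions of tropical curves: the planar case}, Proceedings of the G\"okova Geometry-Topology Conference 2008.

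\bibitem{CD} F.~Cossec and I.~Dolgachev, \emph{Enriques surfaces.~I}, Progress in Mathematics 76, Birkh\"auser, 1989.

\bibitem{dJO} A.~J.~de Jong and F.~Oort, \emph{On extending families of curves}, J. Algebraic Geom. 6 (1997).

\bibitem{DR} S.~Di Rocco, \emph{Generation of $k$-jets on toric varieties}, Math. Z. 231 (1999).

\bibitem{EGL} G.~Ellingsrud, L.~G\"ottsche and M.~Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001), arXiv:math/9904095.

\bibitem{Ga} V.~M.~Galkin, \emph{Zeta functions of some one-dimensional rings}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

\bibitem{Go} I.~J.~Good, \emph{Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes}, Proc. Cambridge Philos. Soc. 56 (1960).

\bibitem{GK} L.~G\"ottsche and B.~Kikwai, \emph{Refined node polynomials via long edge graphs}, arXiv:1511.02726.

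\bibitem{GS1} L.~G\"ottsche and V.~Shende, \emph{Refined curve counting on complex surfaces}, Geom. Topol. 18 (2014), arXiv:1208.1973.

\bibitem{GS2} L.~G\"ottsche and V.~Shende, \emph{The $\chi_{-y}$-genera of relative Hilbert schemes for linear systems on Abelian and K3 surfaces}, Algebr. Geom. 2 (2015).

\bibitem{Ka} N.~M.~Katz, \emph{$E$-polynomials, zeta-equivalence, and polynomial-count varieties}, appendix to T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. 174 (2008).

\bibitem{KST} M.~Kool, V.~Shende and R.~P.~Thomas, \emph{A short proof of the G\"ottsche conjecture}, Geom. Topol. 15 (2011).

\bibitem{Ne} A.~Negu\c{t}, \emph{Shuffle algebras associated to surfaces}, Selecta Math. 25 (2019).

\bibitem{NS} N.~Nekrasov and S.~Shatashvili, \emph{Quantization of integrable systems and four dimensional gauge theories}, arXiv:0908.4052.

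\bibitem{Sa} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem{St} R.~P.~Stanley, \emph{Log-concave and unimodal sequences in algebra, combinatorics, and geometry}, Ann. New York Acad. Sci. 576 (1989).

\bibitem{YL} C.~N.~Yang and T.~D.~Lee, \emph{Statistical theory of equations of state and phase transitions.~I}, Phys. Rev. 87 (1952).

\bibitem{Yu} Z.~Yun, \emph{Orbital integrals and Dedekind zeta functions}, in \emph{The legacy of Srinivasa Ramanujan}, Ramanujan Math. Soc. Lect. Notes Ser. 20, 2013.

\end{thebibliography}

\end{document}
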